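\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ov}{\overline}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\pf}{\noindent{\bf Proof: }}
\newcommand{\eop}{\hfill$\Box$\medskip}

\begin{document}
\title{Non-Archimedean intersection indices on smooth projective varieties and the Beilinson--Bloch height pairing}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf Abstract}
We construct local intersection indices of homologically trivial cycles on every smooth projective variety over a $p$-adic field. The construction needs neither regular models, nor the standard conjectures, nor the weight-monodromy conjecture. It uses instead the Hodge metric given by an auxiliary complex embedding. We deduce that the conditionally defined height pairing of Beilinson and Bloch extends, compatibly with all correspondences, to all smooth projective varieties over number fields.

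\bigskip
\centerline{\bf R\'esum\'e}
Nous construisons des indices d'intersection locaux pour les cycles homologiquement triviaux de toute vari\'et\'e projective lisse sur un corps $p$-adique, sans supposer la conjecture de monodromie-poids. Il en r\'esulte un prolongement fonctoriel de l'accouplement de Beilinson--Bloch.

\bigskip
\centerline{{\bf MSC}(2020): 14G40, 14C17, 14C25, 14C30}
\centerline{{\bf Keywords:} intersection theory, height pairing, monodromy, Hodge metric}

\section{Introduction}

This paper is concerned with the existence of non-Archimedean intersection indices in arbitrary codimension.

Let $X$ be a smooth projective variety of dimension $n$ over a number field. Let $z$ and $w$ be disjoint, homologically trivial cycles whose codimensions add up to $n+1$. According to Beilinson \cite{be} and Bloch \cite{bl}, they should have a height pairing, which is a sum of local indices. On projective space the index at a finite place is an ordinary intersection number. For linear cycles Werner \cite{we}, following Manin \cite{ma}, expressed it by distances in a Bruhat--Tits building, in order to carry this geometry over to the infinite places. For general $X$ the difficulty lies on the other side: the Archimedean index always exists, and the non-Archimedean one has only been defined conditionally.

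There are two such definitions. The geometric one requires a regular model and extensions of the cycles which are cohomologically trivial on it. For semistable models their existence follows from the standard conjectures, see \cite{bgs} and \cite{zh1}. Unconditional results are available for special varieties, see \cite{ku} and \cite{zh2}. The second definition is Beilinson's $\ell$-adic index. It is turned into a complex number by choosing an embedding $\iota:\Q_\ell\to\C$, as in \cite{li}. It requires the local $\ell$-adic Abel--Jacobi classes of both cycles to vanish. This follows from the weight-monodromy conjecture, which is known for instance for surfaces, abelian varieties and complete intersections \cite{sch}, but is open in general.

Our main results remove these hypotheses. Fix a prime $\ell\neq p$ and embeddings $\iota:\Q_\ell\to\C$ and $\sigma:\ov\Q_p\to\C$. In Theorem 5.1 we define an index $\langle z,w\rangle_p$ for \emph{all} disjoint homologically trivial cycles as above on \emph{all} smooth projective varieties over $\ov\Q_p$. It is bilinear and symmetric, satisfies the projection formula, and takes the expected values on principal cycles. It agrees with the $\ell$-adic index and with the geometric index wherever these are defined. In Theorem 5.2 we add up the local indices and obtain pairings
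\[ h: CH^k(X)_{\rm hom}\times CH^{n+1-k}(X)_{\rm hom}\longrightarrow\R \]
for all smooth projective varieties over $\ov\Q$, such that $h(\Gamma_*z,w)=h(z,{}^t\Gamma_*w)$ for every correspondence $\Gamma$.

The idea is the following. Beilinson's index is computed from classes on the complements of $z$ and $w$ which have the right residues and are invariant under monodromy. Such classes are not known to exist. We take instead classes whose monodromy is as small as possible for the Hodge metric. Although this metric has nothing to do with the prime $p$, the least squares problem turns out to be compatible with all morphisms.

The description of the $\ell$-adic index by a monodromy operator is due to Scholl \cite{sc}; see also \cite{na}. Real splittings of mixed Hodge structures enter Hain's treatment of the Archimedean index \cite{ha}. Bloch, Gillet and Soul\'e \cite{bgs} use a Laplacian on the special fibre, whose positivity rests on the standard conjectures. The use of polarizations to control adjoints of correspondences is familiar from \cite{an}.

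We do not prove that the index is independent of the auxiliary choices. The weight-monodromy conjecture would make it independent of $\sigma$. Unconditionally we show that the choices can change it only by a pairing on Griffiths groups (Proposition 5.3).

\section{Intersection theory}

Here we fix our terminology and collect the known constructions. A \emph{variety} is smooth, projective and connected over an algebraically closed field of characteristic $0$. Cycles and Chow groups have rational coefficients, and $|z|$ is the support of $z$.

Let $X$ be a variety of dimension $n$, and put $k'=n+1-k$. A \emph{linked pair} $(z,w)$ on $X$ consists of homologically trivial cycles with disjoint supports, where $z$ has codimension $k$ and $w$ has codimension $k'$, i.e.\ dimension $k-1$.

Let $f:Y\to X$ be a morphism of varieties. Let $z$ be a homologically trivial cycle of codimension $k$ on $X$, and $w$ a homologically trivial cycle of dimension $k-1$ on $Y$. We call $(z,w)$ \emph{admissible for $f$} if $f^{-1}|z|$ has codimension $\geq k$ and does not meet $|w|$. Then $f^*z$ is a well-defined cycle, and $(f^*z,w)$ and $(z,f_*w)$ are linked pairs.

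\begin{defi}
A linking rule assigns a number $\lambda(z,w)$ to every linked pair on every variety over the given field, so that

{\rm (L1)} $\lambda$ is $\Q$-bilinear and symmetric,

{\rm (L2)} $\lambda(f^*z,w)=\lambda(z,f_*w)$ whenever $(z,w)$ is admissible for $f$.
\end{defi}

\begin{lem}
A linking rule which vanishes on all projective spaces induces pairings on $CH^k(X)_{\rm hom}\times CH^{k'}(X)_{\rm hom}$. They satisfy $\lambda(\Gamma_*z,w)=\lambda(z,{}^t\Gamma_*w)$ for all correspondences $\Gamma$.
\end{lem}

\pf We use Chow's moving lemma and the main step of its proof, see \cite{ro}. Embed $X$ in $\PP^m$, and fix finitely many closed subvarieties of $X$. The main step says that for a general linear projection $\pi:X\to\PP^n$, passing from a cycle $w$ to $w-\pi^*\pi_*w$ lowers each positive excess of intersection with these subvarieties, and keeps proper intersections proper.

Let $(z,w)$ be a linked pair. The join of $|z|$ and $|w|$ in $\PP^m$ has dimension $\leq n$, so it misses a general centre of projection. Hence $\pi|z|\cap\pi|w|=\emptyset$. Therefore $(z,\pi^*\pi_*w)$ is a linked pair, and (L1) and (L2) give
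\[\lambda(z,\pi^*\pi_*w)=\lambda(\pi_*z,\pi_*w)=0 .\]
Repeating this, we can make $w$ meet finitely many given subvarieties properly, keeping it disjoint from $z$ and without changing $\lambda(z,w)$.

Suppose that $z$ is rationally trivial. By resolution of singularities we can write
\[z=\sum_i c_i\,g_{i*}\varphi_i^*([0]-[\infty]),\]
where $g_i:Y_i\to X$ is birational onto its image $Z_i$ of dimension $k'$, and $\varphi_i:Y_i\to\PP^1$ is a non-constant morphism. Choose a proper closed subset $S_i\subset Z_i$ which contains $g_i\varphi_i^{-1}\{0,\infty\}$ and outside of which $g_i$ is an isomorphism. We may assume that $w$ meets $Z_i$ and $S_i$ properly. This means that $|w|\cap Z_i$ is finite and $|w|\cap S_i$ is empty. Applying (L2) to $g_i$ and to $\varphi_i$ we find
\[\lambda(z,w)=\sum_i c_i\,\lambda([0]-[\infty],\,\varphi_{i*}g_i^*w)=0 .\]

Any two classes can be represented by a linked pair. If $(z,w)$ and $(z',w')$ represent the same classes, choose $w''$ rationally equivalent to $w$ and disjoint from $|z|\cup|z'|$. Then
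\[\lambda(z,w)=\lambda(z,w'')=\lambda(z',w'')=\lambda(z',w').\]
So $\lambda$ descends to Chow groups.

Given $f:Y\to X$ and a cycle $w$ on $Y$, we can move $z$ so that it meets $f|w|$ and the loci of constant fibre dimension of $f$ properly. Then $(z,w)$ is admissible, so (L2) holds for all classes. Finally, a prime correspondence acts as $g_*f^*$, where $f$ and $g$ are the two projections of a desingularization. This gives the last assertion.\eop

We now recall three indices.

\medskip\noindent{\bf The Archimedean index.} Let $(z,w)$ be a linked pair over $\C$. There is a Green form $g_z$ of logarithmic type along $|z|$ with $dd^cg_z+\delta_z=0$. The number
\[\langle z,w\rangle_\infty=\tfrac12\int_w g_z\]
does not depend on the choice of $g_z$ and defines a linking rule, see \cite{be}, \S3, and \cite{gs}, \S2 and 4.3.8.

\medskip\noindent{\bf The geometric index.} Let $v$ be the valuation on $\ov\Q_p$ with $v(p)=1$, and fix a prime $\ell\neq p$. By $K$ we always denote a finite extension of the maximal unramified extension of $\Q_p$. We write $R$ for its valuation ring and $e_K$ for its ramification index.

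Let $(z,w)$ be a linked pair on $X$, all defined over $K$. Let $\cX$ be a regular, flat, projective model of $X$ over $R$, and let $\tilde z$, $\tilde w$ be cycles on $\cX$ extending $z$ and $w$. Their supports meet only in the special fibre, so they have an intersection number $\tilde z\cdot\tilde w\in\Q$, see \cite{gs}. We call $\tilde z$ \emph{flat} if its class in $H^{2k}(\cX,\Q_\ell(k))$ is zero. If $\cX$ is smooth over $R$, the closure of $z$ is flat, by smooth and proper base change.

\medskip\noindent{\bf The $\ell$-adic index.} We call $z$ \emph{locally trivial} if its class in $H^{2k}(X_K,\Q_\ell(k))$ vanishes for some $K$. In this case there is a class
\[\alpha\in H^{2k-1}((X-|z|)_K,\Q_\ell(k))\]
whose boundary is the class of $z$ with supports. Restricting $\alpha$ to $|w|$ and integrating over $w$ gives an element of $H^1(K,\Q_\ell(1))$. We identify this group with $\Q_\ell$ so that the Kummer class of $p$ becomes $1$. If $w$ is also locally trivial, the result does not depend on $\alpha$. Up to a sign fixed by conventions, it is Beilinson's index $\langle z,w\rangle_\ell$.

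Cycles with flat extensions are locally trivial, and by \cite{be}, \S2 (see also \cite{ll}, Appendix B) we have
\begin{equation}
\langle z,w\rangle_\ell=\frac{1}{e_K}\,\tilde z\cdot\tilde w\qquad\mbox{if $\tilde z$ and $\tilde w$ are flat.}
\end{equation}

\medskip\noindent{\bf An example.} We will need one pair of index $1$ for each $n$ and each $1\leq k\leq n$. Let $M=M_1\oplus R^2\oplus M_2$, with $M_1$ and $M_2$ free of ranks $n-k$ and $k-1$. On the projective space $\PP(M)$ of lines in $M$ put
\begin{align*}
\tilde z&=\PP(M_1\oplus R(1,0))-\PP(M_1\oplus R(0,1)),\\
\tilde w&=\PP(R(1,p)\oplus M_2)-\PP(R(1,1)\oplus M_2).
\end{align*}
Both cycles are flat. Only their first components meet, and they meet in one closed point. By \cite{we}, Theorem 3.4, the intersection number is the valuation in $R$ of a determinant, here of $p$. Hence $\langle z,w\rangle_\ell=1$.

\section{Potentials and monodromy}

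In this section and the next, varieties are defined over $\ov\Q_p$. We fix embeddings $\sigma:\ov\Q_p\to\C$ and $\iota:\Q_\ell\to\C$. The roots of unity $e^{2\pi i/\ell^m}$ trivialize $\Q_\ell(1)$, so we omit Tate twists. For a scheme $U$ of finite type over $\ov\Q_p$, Artin's comparison theorem allows us to write
\[H^i(U)=H^i_{\mbox{\scriptsize\'et}}(U,\Q_\ell)\otimes_\iota\C=H^i(\sigma U(\C),\C).\]
We do the same for relative cohomology and for cohomology with supports.

The singular cohomology carries Deligne's mixed Hodge structure \cite{de}. The \'etale cohomology carries the monodromy operator $N$. Namely, let $t$ be the $\Z_\ell$-valued character of the inertia group given by its action on the $\ell$-power roots of $p$. By Grothendieck's theorem (\cite{st}, Appendix), every $g$ in a sufficiently small open subgroup of inertia acts as $\exp(t(g)N)$, with $N$ nilpotent. The operator $N$ commutes with pull-backs, Gysin maps and boundary maps. It is a derivation for cup products, and it kills cycle classes.

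Let $X$ be a variety and $A\subset X$ a closed subset of codimension $\geq k$. By purity $H^i_A(X)=0$ for $i<2k$, and $H^{2k}_A(X)$ is spanned by cycle classes. So we have an exact sequence
\begin{equation}
0\to H^{2k-1}(X)\to H^{2k-1}(X-A)\stackrel{\partial}{\to}H^{2k}_A(X)\to H^{2k}(X),
\end{equation}
and $N$ vanishes on $H^{2k}_A(X)$.

\begin{defi}
Let $z$ be a homologically trivial cycle of codimension $k$ with support in $A$. A potential of $z$ is a class $e\in H^{2k-1}(X-A)$ with $\partial e=\cl(z)$. It is called invariant if $Ne=0$.
\end{defi}

By (2) the potentials of $z$ form an affine space under $H^{2k-1}(X)$, and $Ne$ lies in $H^{2k-1}(X)$ for each of them. If $z$ is locally trivial, the class $\alpha$ of section 2 yields an invariant potential.

Now let $B\subset X$ be closed of dimension $\leq k-1$ and disjoint from $A$. We have exact sequences
\begin{gather}
H^{2k-2}(X-A)\to H^{2k-2}(B)\stackrel{\delta}{\to}H^{2k-1}(X-A,B)\to H^{2k-1}(X-A)\to0,\\
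0\to H^{2k-1}(X,B)\to H^{2k-1}(X-A,B)\to H^{2k}_A(X).
\end{gather}
The operator $N$ vanishes on $H^{2k-2}(B)$, which is dual to the span of the $(k-1)$-dimensional components of $B$. Given $e\in H^{2k-1}(X-A)$, choose a lift $\tilde e\in H^{2k-1}(X-A,B)$. By (3) the class $N\tilde e$ does not depend on the lift. By (4) it lies in
\[H^{2k-1}(X,B)=H^{2k-1}_c(X-B).\]
For $e'\in H^{2k'-1}(X-B)$ we can therefore define
\[[e,e']=\int_{X-B}N\tilde e\cup e' .\]
The hypotheses on $(A,k)$ and $(B,k')$ are symmetric, so $[e',e]$ is defined as well.

\begin{lem}
We have $[e,e']=[e',e]$.
\end{lem}

\pf Let $j_A$ and $j_B$ be the inclusions of $X-A$ and $X-B$, and put
\[F=Rj_{A*}\Q_\ell\otimes j_{B!}\Q_\ell,\qquad F'=Rj_{B*}\Q_\ell\otimes j_{A!}\Q_\ell .\]
Since $A$ and $B$ are disjoint, $F$ computes the cohomology of $(X-A,B)$, and $F'$ that of $(X-B,A)$. The product $F\otimes F'$ is the extension by zero of the constant sheaf on $X-(A\cup B)$. Cup product and trace thus give a pairing
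\[\{\ ,\ \}:H^{2k-1}(X-A,B)\times H^{2k'-1}(X-B,A)\to\C .\]
It satisfies $\{Nx,y\}+\{x,Ny\}=0$. Both degrees are odd, so it changes sign when the factors are interchanged.

The map $j_{B!}\Q_\ell\otimes F'\to F\otimes F'$ is an isomorphism. Hence $\{x,\tilde e'\}=\int_{X-B}x\cup e'$ for $x\in H^{2k-1}(X,B)$. It follows that
\[[e,e']=\{N\tilde e,\tilde e'\}=-\{\tilde e,N\tilde e'\}=\{N\tilde e',\tilde e\}=[e',e].\]
\eop

Let $f:Y\to X$ be a morphism, with $\dim Y=m$. Let $A',B'\subset Y$ be disjoint closed subsets of codimension $\geq k$ and of dimension $\leq k-1$, respectively, such that $f^{-1}A\subset A'$ and $f(B')\subset B$. We write
\[f_*:H^{2m-2k+1}(Y-B')\to H^{2k'-1}(X-B)\]
for the restriction to $Y-f^{-1}B$ followed by the Gysin map. Under Poincar\'e duality it is the transpose of $f^*:H^{2k-1}(X,B)\to H^{2k-1}(Y,B')$. Both $f^*$ and $f_*$ commute with $\partial$ and with cycle classes, so they map potentials to potentials.

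\begin{lem}
For $e\in H^{2k-1}(X-A)$ and $e'\in H^{2m-2k+1}(Y-B')$ we have $[f^*e,e']=[e,f_*e']$. In particular, the bracket does not change when $A$ and $B$ are enlarged subject to our hypotheses.
\end{lem}

\pf The morphism $f$ induces maps of pairs $(Y-A',B')\to(X-A,B)$ and $(Y,B')\to(X,B)$. Hence $f^*\tilde e$ is a lift of $f^*e$, and $Nf^*\tilde e=f^*N\tilde e$ in $H^{2k-1}(Y,B')$. The formula follows by transposition. For the last claim take $f={\rm id}$.\eop

The link between the bracket and intersection theory is the following result, which is essentially \cite{sc}, Theorem 5.3.

\begin{thm}
There is a universal sign $\varepsilon$ with the following property. If $(z,w)$ is a linked pair of locally trivial cycles, and if $e$, $e'$ are invariant potentials of $z$ and $w$, then
\[\varepsilon\,[e,e']=\iota\langle z,w\rangle_\ell .\]
\end{thm}

\pf Put $A=|z|$ and $B=|w|$. Since $Ne=0$, sequence (3) gives $N\tilde e=\delta\beta$ for some $\beta\in H^{2k-2}(B)$. As $\delta$ and $\partial$ are transposes of each other up to sign, we get
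\begin{equation}
[e,e']=\pm\int_w\beta .
\end{equation}
So for invariant $e$ the bracket does not depend on the potential $e'$. By Lemma 3.2, for invariant $e'$ it does not depend on $e$. We may therefore assume that $e$ comes from a class $\alpha$ as in section 2. We enlarge $K$ so that its Galois group acts through $\exp(tN)$ on all groups in (3).

Let $D$ be the cokernel of the first map in (3). By purity $H^{2k-2}(X)$ surjects onto $H^{2k-2}(X-A)$. Since $w$ is homologically trivial, $\int_w$ factors through $D$. Moreover $H^{2k-1}(B)=0$, so the restriction of $\alpha$ to $B$ defines a class in $H^1(K,D)$.

We compute this class in the double complex of Galois cochains. There $\alpha$ has components $x$ and $(y_g)$ with $dx=0$ and $gx-x=\pm dy_g$. After modifying by a coboundary we can assume that $x$ vanishes on $B$, so that it represents $\tilde e$. Then $\alpha|_B$ is given by the cocycle $g\mapsto y_g|_B$, and
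\[\pm\delta(y_g|_B)=g\tilde e-\tilde e=t(g)N\tilde e=t(g)\,\delta\beta .\]
Here we used $N^2\tilde e=\delta N\beta=0$. Since $t$ is the Kummer cocycle of $p$, we conclude that $\iota\langle z,w\rangle_\ell=\pm\int_w\beta$. Together with (5) this proves our formula with a sign $\varepsilon(n,k)$ which depends at most on $n$ and $k$.

Now consider the example of section 2. Lemma 3.2 and the symmetry of intersection numbers give $\varepsilon(n,k)=\varepsilon(n,n+1-k)$. Enlarging $M_1$ gives a linear embedding $\PP^n\to\PP^{n+1}$, and Lemma 3.3 for this embedding gives $\varepsilon(n,k)=\varepsilon(n+1,k)$. Hence
\[\varepsilon(n,k)=\varepsilon(k,k)=\varepsilon(k,1)=\varepsilon(1,1).\]
\eop

\section{The Hodge metric}

Our task is now to select a potential for every homologically trivial cycle. The selection must be functorial, and it must be invariant whenever this is possible. We begin with linear algebra.

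Let $N$ be an endomorphism of a finite-dimensional Hermitian space $V$, and let $N^\dagger$ be its adjoint. The Moore--Penrose inverse of $N$ is
\[N^+=\lim_{s\to0^+}(N^\dagger N+s)^{-1}N^\dagger .\]
The singular value decomposition shows that the limit exists and that $NN^+$ is the orthogonal projection onto $NV$.

\begin{lem}
Let $(V_1,N_1)$ and $(V_2,N_2)$ be two such pairs. Let $\gamma:V_1\to V_2$ be linear with $\gamma N_1=N_2\gamma$ and $\gamma^\dagger N_2=N_1\gamma^\dagger$. Then $\gamma N_1^+=N_2^+\gamma$.
\end{lem}

\pf The adjoint of the second relation is $N_2^\dagger\gamma=\gamma N_1^\dagger$. So $\gamma$ intertwines the operators $(N_i^\dagger N_i+s)^{-1}N_i^\dagger$, and we can pass to the limit.\eop

Let $L$ be the class of an ample line bundle on $X$. Every $x\in H^i(X)$ has a Lefschetz decomposition $x=\sum_rL^rx_r$, with $x_r$ primitive of degree $i-2r$. Let $C$ be the Weil operator. By the Hodge--Riemann relations, the signs in
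\[Q(x,y)=\sum_r\pm\int_Xx_r\cup y_r\cup L^{n-i+2r}\]
can be chosen so that $Q(x,C\ov y)$ is a positive definite Hermitian form on $H^i(X)$. This is the \emph{Hodge metric}. From now on $N^+$ denotes the Moore--Penrose inverse of the monodromy operator for this metric.

There is no reason for $N$ to commute with $C$ or with complex conjugation. Nevertheless we have:

\begin{lem}
The operator $N^+$ on $H^i(X)$ does not depend on $L$. It commutes with $f^*$ and $f_*$ for every morphism $f$ of varieties.
\end{lem}

\pf Since $N$ is a derivation and kills $L$, it preserves the Lefschetz decomposition and satisfies
\begin{equation}
Q(Nx,y)+Q(x,Ny)=0 .
\end{equation}
Let $\gamma$ be $f^*$ or $f_*$, and choose arbitrary ample classes on the two varieties. Let $\gamma^t$ be the transpose of $\gamma$ with respect to the two forms $Q$. As $\gamma$ commutes with $N$, (6) shows that $\gamma^t$ commutes with $N$.

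The map $\gamma$ is real and commutes with $C$. The forms $Q$ are real and $C$-invariant. Hence $\gamma^t$ is also real and commutes with $C$, so that
\[Q(\gamma x,C\ov y)=Q(x,\gamma^tC\ov y)=Q(x,C\,\ov{\gamma^ty}).\]
Thus $\gamma^\dagger=\gamma^t$, and Lemma 4.1 applies. The case of the identity morphism with two different ample classes gives the first claim.\eop

\begin{lem}
Let $A\subset X$ be closed of codimension $\geq k$, and let $z$ be a homologically trivial cycle of codimension $k$ with support in $A$. Then $z$ has a unique potential $u_z$ which is real and lies in the step $F^k$ of the Hodge filtration.
\end{lem}

\pf The maps in (2) are morphisms of mixed Hodge structures, hence strict for $F$. The class $\cl(z)$ is real and lies in $F^k$. So $z$ has a real potential $e_1$ and a potential $e_2\in F^k$. Their difference lies in $V=H^{2k-1}(X)$, which is pure of weight $2k-1$. Therefore $V=V_\R\oplus F^kV$ as a real vector space. Write $e_1-e_2=a+b$ accordingly. Then $u_z=e_1-a=e_2+b$ has the required properties. It is unique because $V_\R\cap F^kV=0$.\eop

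\begin{defi}
The harmonic potential of $z$ is
\[e_z=u_z-N^+(Nu_z).\]
\end{defi}

This makes sense since $Nu_z\in H^{2k-1}(X)$. The class $Ne_z$ is the component of $Nu_z$ orthogonal to $NH^{2k-1}(X)$. So $e_z$ minimizes the Hodge norm of $Ne$ among all potentials $e$ of $z$.

\begin{prop}
\quad

{\rm i)} The harmonic potential is $\Q$-linear in $z$ and compatible with enlarging $A$.

{\rm ii)} If $(z,w)$ is admissible for $f:Y\to X$, then $f^*e_z=e_{f^*z}$ and $f_*e_w=e_{f_*w}$.

{\rm iii)} If $z$ has an invariant potential, then $e_z$ is invariant.
\end{prop}

\pf In ii) the potentials of $f^*z$ and $f_*w$ are taken on the complements of $f^{-1}|z|$ and $f|w|$. Restriction maps and $f^*$ are morphisms of mixed Hodge structures, and $f_*$ is one of type $(n-m,n-m)$, where $m=\dim Y$. By the uniqueness in Lemma 4.3, the statements i) and ii) hold for $u_z$ in place of $e_z$. The maps in question commute with $N$. On the cohomology of $X$ and $Y$ they commute with $N^+$, by Lemma 4.2. This proves i) and ii).

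If $e$ is an invariant potential, then $Nu_z=N(u_z-e)$ lies in $NH^{2k-1}(X)$. Hence $Ne_z=(1-NN^+)Nu_z=0$.\eop

\section{Intersection indices via harmonic potentials}

For a linked pair $(z,w)$ on a variety over $\ov\Q_p$ we put
\[\langle z,w\rangle_p=\varepsilon\,[e_z,e_w]\in\C,\]
where $\varepsilon$ is the sign of Theorem 3.4.

\begin{thm}
The index $\langle\ ,\ \rangle_p$ is a linking rule on all smooth projective varieties over $\ov\Q_p$. It has the following properties.

{\rm a)} If $z$ and $w$ are locally trivial, then $\langle z,w\rangle_p=\iota\langle z,w\rangle_\ell$.

{\rm b)} If $z$ and $w$ have flat extensions $\tilde z$, $\tilde w$ to a regular model over $R$, then $\langle z,w\rangle_p=\tilde z\cdot\tilde w/e_K$.

{\rm c)} Let $Y$ be a variety of dimension $k'$, with morphisms $g:Y\to X$ and $\varphi:Y\to\PP^1$, where $\varphi$ is not constant. Let $w$ be homologically trivial of codimension $k'$ on $X$, and assume that $g^{-1}|w|$ is finite and disjoint from ${\rm div}(\varphi)$. If $g^*w=\sum_im_i[y_i]$, then
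\[\langle g_*{\rm div}(\varphi),w\rangle_p=\sum_im_i\,v(\varphi(y_i)).\]

If $\rho:\C\to\Q$ is $\Q$-linear with $\rho(1)=1$, then $\rho\langle\ ,\ \rangle_p$ is a linking rule with rational values which satisfies {\rm b)} and {\rm c)}.
\end{thm}

\pf By Lemma 3.3 and Proposition 4.5 i), the index can be computed with any closed sets $A\supset|z|$ and $B\supset|w|$ as in section 3. So it is bilinear. It is symmetric by Lemma 3.2. If $(z,w)$ is admissible for $f$, then Proposition 4.5 ii) and Lemma 3.3 give
\[[e_{f^*z},e_w]=[f^*e_z,e_w]=[e_z,f_*e_w]=[e_z,e_{f_*w}],\]
which is (L2).

If $z$ and $w$ are locally trivial, their harmonic potentials are invariant by Proposition 4.5 iii). So a) follows from Theorem 3.4, and b) follows from a) and (1).

In c), two applications of (L2) show that the left hand side is the index of $[0]-[\infty]$ and $\sum_im_i[\varphi(y_i)]$ on $\PP^1$. We compute it by b) on $\PP^1_R$. There the closure of a point $x\neq0,\infty$ meets the closures of $0$ and $\infty$ with multiplicities $e_K\max\{v(x),0\}$ and $e_K\max\{-v(x),0\}$. This gives c).

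The last assertion holds because (L1) and (L2) are $\Q$-linear conditions and the values in b) and c) are rational.\eop

We turn to the global pairing. For every prime $p$ choose $\ell$, $\sigma$ and $\iota$ as above, and fix $\rho$. (One can also take for $\rho$ the real part. What follows only uses that $\rho:\C\to\R$ is $\Q$-linear with $\rho(1)=1$.) Let $(z,w)$ be a linked pair on a variety $X$ over $\ov\Q$. Choose a number field $F$ over which $X$, $z$ and $w$ are defined, and put
\[h(z,w)=\frac1{[F:\Q]}\Big(\sum_{\tau:F\to\C}\langle\tau z,\tau w\rangle_\infty+\sum_p\ \sum_{\tau:F\to\ov\Q_p}\rho\langle\tau z,\tau w\rangle_p\,\log p\Big).\]

\begin{thm}
This sum is finite and independent of $F$. For every smooth projective variety $X$ of dimension $n$ over $\ov\Q$ and every $k$ it induces a bilinear pairing
\[h:CH^k(X)_{\rm hom}\times CH^{n+1-k}(X)_{\rm hom}\longrightarrow\R\]
with the following properties.

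{\rm a)} We have $h(z,w)=h(w,z)$, and $h(\Gamma_*z,w)=h(z,{}^t\Gamma_*w)$ for every correspondence $\Gamma$.

{\rm b)} Suppose that $z$ and $w$ have extensions $\tilde z$, $\tilde w$ to a regular projective model over the ring of integers of $F$ which are flat at every finite place. Then $[F:\Q]\,h(z,w)$ is their Beilinson--Bloch height pairing, i.e.\ the arithmetic intersection number of $(\tilde z,g_z)$ and $(\tilde w,g_w)$.
\end{thm}

\pf Outside finitely many primes, $X$ has a smooth projective model on which the closures of $z$ and $w$ are disjoint. These closures are flat. By Theorem 5.1 b) the corresponding terms vanish, so the sum is finite. Passing to a finite extension $F'$ repeats each term $[F':F]$ times, so $h$ does not depend on $F$. Every local term satisfies (L1) and (L2). Hence $h$ is a linking rule over $\ov\Q$.

Next we prove b) for a linked pair. A finite place of $F$ above $p$, with ramification index $e$ and residue degree $f$, is induced by $ef$ embeddings $\tau$. By Theorem 5.1 b), each of them contributes $e^{-1}(\tilde z\cdot\tilde w)\log p$, where the intersection number is taken at this place. Together they contribute $(\tilde z\cdot\tilde w)\log p^f$. This is the local term of the arithmetic intersection number of \cite{gs}. The Archimedean terms agree by definition, since $dd^cg_z+\delta_z=0$.

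In particular b) applies to $\PP^n$, with the closures of $z$ and $w$ in the standard model. Since the class group of $F$ is finite, a cycle of codimension $k\leq n$ on this model is determined up to rational equivalence by the degree of its generic fibre. So $\tilde z$ is rationally trivial, and $(\tilde z,g_z)$ is equivalent to $(0,\eta)$ for a smooth form $\eta$. Its product with $(\tilde w,g_w)$ is
\[\big(0,\ \eta\wedge(dd^cg_w+\delta_w)\big)=0 .\]
Hence $h$ vanishes on projective spaces. By Lemma 2.2 it descends to Chow groups and satisfies a).\eop

It remains to see how much the auxiliary choices matter.

\begin{prop}
Fix $\ell\neq p$. Any two linking rules over $\ov\Q_p$ which satisfy Theorem 5.1 {\rm b)} agree on all linked pairs in which one cycle is algebraically trivial. Their difference is a pairing on Griffiths groups. The same holds for two rules which satisfy {\rm b)} for different primes $\ell$.
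\end{prop}

\pf On projective space the closures of homologically trivial cycles are flat for every $\ell$. A curve has a regular model over $R$. By Zariski's lemma, a divisor of degree zero has an extension of degree zero on every component of the special fibre, and such an extension is flat for every $\ell$. So the difference $\lambda$ of the two rules vanishes on projective spaces and on curves.

By Lemma 2.2, $\lambda$ descends to Chow groups and is compatible with correspondences. An algebraically trivial class is a sum of classes $\Gamma_*d$, where $d$ is a divisor of degree zero on a curve. For these we have $\lambda(\Gamma_*d,w)=\lambda(d,{}^t\Gamma_*w)=0$.\eop

If the weight-monodromy conjecture holds for $X$, all homologically trivial cycles on $X$ are locally trivial (see \cite{sc}). Then Theorem 5.1 a) shows that our index is the $\ell$-adic one and does not depend on $\sigma$. What we have shown is that the existence of the local indices and of the height pairing, with their formal properties, does not depend on this conjecture. We have not shown that they are unique, nor that the height pairing has the positivity and non-degeneracy predicted in \cite{be}.

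\end{document}
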